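\documentclass[reqno,12pt]{amsart}
\usepackage[margin=2.85cm,footskip=1cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
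\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Amenable amalgamation and the MF property]{On amalgamation over amenable subgroups and the MF property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the fundamental group of a graph of groups is MF when the edge groups are amenable and the vertex groups are MF and coarsely embeddable in Hilbert space. In particular, Hayes's conjecture on amalgamated free products holds for all exact groups, and every amalgamated free product or HNN extension of amenable groups has an MF reduced $C^*$-algebra. For edge groups such as $\Z$, $\Z^2$ and $\Z^3$ the vertex groups may be arbitrary MF groups. On the way we obtain a necessary and sufficient $K$-theoretic condition, valid for all vertex groups. For the groups shown to be MF, the BDF semigroup of the reduced $C^*$-algebra is a group exactly in the amenable case. We close with examples, among them the fundamental groups of all compact $3$-manifolds.
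\end{abstract}

\maketitle

\section{Introduction}

The extension semigroup $\Ext(A)$ of Brown, Douglas and Fillmore is a group when $A$ is separable and nuclear, and Anderson \cite{A} showed that it need not be one in general. For reduced group $C^*$-algebras, non-invertible extensions can be obtained from the MF property of Blackadar and Kirchberg \cite{BK}, which Haagerup and Thorbj{\o}rnsen \cite{HT} established for free groups. Following \cite{Sc2}, we call a group MF if its reduced $C^*$-algebra has matrix approximations which recover both the norm and the canonical trace. Amenable groups are MF \cite{TWW}, and so are free products of MF groups \cite{Ha}.

Our starting point is the theorem of Seebach \cite{Se} that $C_r^*(\star_H G_i)$ is MF when the groups $G_i$ are countable and Abelian. Hayes later conjectured that $G_1\star_H G_2$ is MF whenever $G_1$ and $G_2$ are MF and $H$ is amenable, see Conjecture 1.2 of \cite{Sc2}. Schafhauser \cite{Sc2} proved this when $G_1$ and $G_2$ are amenable and $H$ is normal in both. Gao, Junge, Kunnawalkam Elayavalli, Patchell and Robert \cite{GJKPR} proved it for doubles $G\star_H G$. Doubles over separable subgroups are treated in \cite{GKMP}, and Shulman \cite{Sh} has shown that the \emph{full} $C^*$-algebra of any amalgamated free product of amenable groups is MF.

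Our main result, Theorem \ref{main}, proves the conjecture whenever $G_1$ and $G_2$ embed coarsely in Hilbert space, and hence for all exact groups. The amenable subgroup and its two embeddings are arbitrary. The theorem also covers HNN extensions and, more generally, graphs of groups with amenable edge groups. Instead of being coarsely embeddable, a vertex group may have a reduced $C^*$-algebra satisfying the universal coefficient theorem (UCT), or have matrix approximations by genuine representations. If the edge groups are torsion-free and have no rational homology in degrees $4,8,12,\dots$, then the vertex groups may be any MF groups.

The proof has two parts. First we show that a graph of groups with amenable edge groups has an MF fundamental group if and only if the vertex groups have approximations which agree on the $K_0$-groups of the edge groups (Theorem \ref{criterion}). Then we alter given approximations so that they do agree. The extra hypotheses are used only in the second part. We have not been able to remove them, so the conjecture in its full generality is not settled here, see Remark \ref{open}.

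It follows that $\Ext(C_r^*(\Gamma))$ is not a group for any non-amenable $\Gamma$ to which the theorem applies. The last section applies the theorem to Baumslag--Solitar groups, to $3$-manifold groups and to free-by-cyclic groups with polynomially growing monodromy.

\section{Preliminaries}

Groups are discrete and countable, and graphs are countable. We write $\lambda_G$ for the left regular representation of $G$ and $\tau$ for the canonical trace on $C_r^*(G)$. If $H\subseteq G$ we regard $C_r^*(H)$ as a subalgebra of $C_r^*(G)$. Traces are extended to matrices without normalization, and $\prec$ denotes weak containment.

Fix a free ultrafilter $\omega$ on $\N=\{1,2,\dots\}$. Ultraproducts $\prod_\omega D_n$ and ultrapowers $D_\omega$ are taken with respect to the norm, and carry the limit of any states given on the factors. Let $\cQ$ be the universal UHF algebra. Its trace, and the limit trace on $\cQ_\omega$, are denoted by $\tr$.

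\begin{defn}
A \emph{model} of $G$ is a unital $*$-homomorphism $\pi:C_r^*(G)\to\cQ_\omega$ with $\tr\circ\pi=\tau$. The group $G$ is \emph{MF} if it has a model. It is \emph{purely MF} if it has a model induced by a sequence of group homomorphisms into unitary groups of unital matrix subalgebras of $\cQ$.
\end{defn}

These are the notions used in \cite{Sc2} and \cite{GKMP}. As $\tau$ is faithful, models are injective, so the reduced $C^*$-algebra of an MF group is an MF algebra.

Let $D$ be a unital $C^*$-algebra with a tracial state $\varphi$, and let $u:G\to U(D)$ be any map, extended linearly to $\C[G]$. By a \emph{test} we mean one of the countably many conditions
\[
\|u(gh)-u(g)u(h)\|<\tfrac1m,\qquad |\varphi(u(g))-\tau(g)|<\tfrac1m,\qquad \|u(f)\|<\|\lambda_G(f)\|+\tfrac1m,
\]
where $g,h\in G$, $m\in\N$ and $f\in\C[G]$ has coefficients in $\Q+i\Q$. Maps $u_n:G\to U(\cQ)$ induce a model precisely when each test is passed by $u_n$ for $\omega$-almost all $n$. Every model arises in this way, because unitaries in an ultraproduct lift to sequences of unitaries.

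\begin{lemma}\label{ultra}
Let $D_n$ be unital $C^*$-algebras with tracial states, each admitting a unital trace-preserving $*$-homomorphism into $\cQ_\omega$, and put $\cB=\prod_\omega D_n$. If there is a unital trace-preserving $*$-homomorphism $C_r^*(G)\to\cB_\omega$, then $G$ is MF.
\end{lemma}

\begin{proof}
Fix finitely many tests. By lifting unitaries we find that they are passed by a map into $U(\cB)$, and then by a map into some $U(D_n)$. Hence they are passed by a map into $U(\cQ_\omega)$, and finally by a map into $U(\cQ)$. Now enumerate the tests and choose $u_n:G\to U(\cQ)$ passing the first $n$ of them.
\end{proof}

Let $l_1,\dots,l_d$ be the creation operators on the full Fock space $\cF_d$ over $\C^d$, with vacuum vector $\Omega$. Thus $l_i^*l_j=\delta_{ij}$ and $l_j^*\Omega=0$. The vacuum state is a trace on $\cS_d=C^*(1,l_1+l_1^*,\dots,l_d+l_d^*)$. By \cite{V} and \cite{HT} there is a unital trace-preserving embedding of $\cS_d$, and hence of $M_k\otimes\cS_d$, into $\cQ_\omega$.

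Let ${}^*\Q$ be the ultrapower of the ordered field $\Q$ along $\omega$. An element $(\epsilon_n)$ of ${}^*\Q$ is \emph{infinitesimal} if $\lim_\omega\epsilon_n=0$. A projection $p\in M_r(\cQ_\omega)$ lifts to a sequence of projections $p_n$, and we put $\dim p=(\tr (p_n))_n\in{}^*\Q$. Projections over $\cQ$ are classified by their trace, so projections in $M_r(\cQ_\omega)$ of the same dimension are unitarily equivalent. We get an injective homomorphism
\[
\dim:K_0(\cQ_\omega)\to{}^*\Q .
\]

We will use the following results of Schafhauser, which are Theorem B and a special case of Proposition 4.3 of \cite{Sc1}. See Theorem 3.1 of \cite{Sc3} for this form of the second statement. Its hypotheses hold because $C_r^*(H)$ is nuclear and satisfies the UCT \cite{T}, and $\tau$ is faithful and quasidiagonal \cite{TWW}.

\begin{theorem}\label{unique}
Let $H$ be an amenable group.
\begin{enumerate}[(i)]
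\item There is a unital trace-preserving embedding $C_r^*(H)\to\cQ$. In particular $H$ is MF and $\tau$ takes rational values on $K_0(C_r^*(H))$.
\item Two models of $H$ which induce the same map on $K_0$ are conjugate by a unitary in $\cQ_\omega$.
\end{enumerate}
\end{theorem}

Finally we fix notation for graphs of groups, see \cite{Ser} and \cite{Ba}. Each edge $e$ of a graph has an origin $o(e)$ and a reverse $\bar e\ne e$. A graph of groups is a connected graph together with vertex groups $G_v$, edge groups $H_e=H_{\bar e}$ and monomorphisms $\alpha_e:H_e\to G_{o(e)}$. Its path group $\Pi$ is generated by the groups $G_v$ and by letters $t_e$, subject to
\begin{equation}\label{relations}
t_{\bar e}=t_e^{-1},\qquad t_e\alpha_{\bar e}(h)t_e^{-1}=\alpha_e(h)\quad(h\in H_e).
\end{equation}
The vertex groups embed in $\Pi$. The group $\Pi$ acts on the graph with vertex set $\bigsqcup_v\Pi/G_v$ and edge set $\bigsqcup_e\Pi/\alpha_e(H_e)$. If we write the cosets as $[\gamma,v]$ and $[\gamma,e]$, the structure maps of this graph are
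\[
o([\gamma,e])=[\gamma,o(e)],\qquad \overline{[\gamma,e]}=[\gamma t_e,\bar e].
\]
Fix a vertex $v_0$. The component of $[1,v_0]$ is a tree, the Bass--Serre tree, and its stabilizer $\Gamma\subseteq\Pi$ is the fundamental group. Amalgamated free products, with finitely or countably many factors, and HNN extensions are special cases.

\section{The result}

We start with a way of recognizing representations of the reduced $C^*$-algebra of a group acting on a tree. The proof is an operator-valued form of the familiar averaging along geodesics in a tree, cf.\ Section 5.2 of \cite{BO}.

\begin{lemma}\label{tree}
Let $\Gamma$ act on a tree $T$ and let $\rho$ be a unitary representation of $\Gamma$ on $\cH$. Suppose that there are positive operators $P_e$ on $\cH$, indexed by the edges of $T$, such that
\[
P_{\gamma e}=\rho(\gamma)P_e\rho(\gamma)^*,\qquad P_e+P_{\bar e}=1,\qquad \sum_{o(f)=x}P_f\le1
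\]
for all $\gamma\in\Gamma$, all edges $e$ and all vertices $x$.
\begin{enumerate}[(i)]
\item If $\rho|_{\Gamma_x}\prec\lambda_{\Gamma_x}$ for every vertex stabilizer $\Gamma_x$, then $\rho\prec\lambda_\Gamma$.
\item If $\xi\in\cH$ satisfies $P_e\xi=0$ for all $e$ with origin $x$, then $\langle\rho(\gamma)\xi,\xi\rangle=0$ for all $\gamma\notin\Gamma_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
All sums are taken in the strong topology. Put $R_x=1-\sum_{o(f)=x}P_f\ge0$. If $e$ ends at $y$, then
\begin{equation}\label{split}
P_e=1-P_{\bar e}=R_y+\sum_{o(f)=y,\ f\ne\bar e}P_f .
\end{equation}

(i) Let $Z$ be the $\Gamma$-set consisting of all edges of $T$ and all pairs $(y,j)$, where $y$ is a vertex and $j\in\N$. Put $W_e=P_e$ and $W_{(y,j)}=R_y$. For a vertex $x$ and $r\in\N$, let $S_r(x)\subseteq Z$ consist of the last edges of the geodesics of length $r$ starting at $x$, together with the pairs $(y,j)$ for which $d(x,y)+j=r$. For fixed $x$ these sets are disjoint, and \eqref{split} shows by induction on $r$ that $\sum_{z\in S_r(x)}W_z=1$. Given $N\in\N$, put $Z_N(x)=S_1(x)\cup\dots\cup S_N(x)$ and define an isometry $V_x:\cH\to\ell^2(Z)\otimes\cH$ by
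\[
V_x\eta=N^{-1/2}\sum_{z\in Z_N(x)}\delta_z\otimes W_z^{1/2}\eta .
\]

Let $x'$ be adjacent to $x$. Apart from the edge from $x$ to $x'$, every element of $S_r(x)$ belongs to $S_{r-1}(x')$ or to $S_{r+1}(x')$. Hence $Z_N(x)\setminus Z_N(x')\subseteq S_1(x)\cup S_N(x)$. The same holds with $x$ and $x'$ interchanged, so $\|V_x-V_{x'}\|^2\le4/N$.

Let $\lambda_Z$ be the permutation representation on $\ell^2(Z)$. Since $(\lambda_Z\otimes\rho)(\gamma)V_x=V_{\gamma x}\rho(\gamma)$, we obtain
\[
\|V_x^*(\lambda_Z\otimes\rho)(\gamma)V_x-\rho(\gamma)\|\le 2N^{-1/2}d(x,\gamma x).
\]
Letting $N\to\infty$ gives $\rho\prec\lambda_Z\otimes\rho$. The latter is a direct sum of induced representations $\operatorname{Ind}_{\Gamma_z}^\Gamma(\rho|_{\Gamma_z})$ with $z\in Z$. Each $\Gamma_z$ fixes a vertex, so $\rho|_{\Gamma_z}\prec\lambda_{\Gamma_z}$. Induction preserves weak containment (Theorem F.3.5 of \cite{BHV}), and therefore $\lambda_Z\otimes\rho\prec\lambda_\Gamma$.

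(ii) Let $e$ be the first and $f$ the last edge of the geodesic from $x$ to $\gamma x$. By \eqref{split} we have $P_f\le P_e$, so $P_f\xi=0$. The edge $\gamma^{-1}\bar f$ has origin $x$, so $P_{\bar f}\rho(\gamma)\xi=0$. Thus $\langle\rho(\gamma)\xi,\xi\rangle=\langle(P_f+P_{\bar f})\rho(\gamma)\xi,\xi\rangle=0$.
\end{proof}

The operators $P_e$ will come from isometries by way of the next lemma.

\begin{lemma}\label{wold}
Let $L$ be an isometry on a Hilbert space. There are a unitary $w\in C^*(1,L+L^*)$ and positive operators $q_+,q_-$ such that
\[
q_++q_-=LL^*,\qquad q_++wq_-w^*=1,
\]
and such that every unitary commuting with $L$ commutes with $w$, $q_+$ and $q_-$.
\end{lemma}

\begin{proof}
Let $\mu$ be the semicircle law on $[-2,2]$, let $f(s)=\exp(2\pi i\,\mu([-2,s]))$ and put $w=f(L+L^*)$.

Suppose first that $L$ is the unilateral shift $S$, and let $\delta_0$ be a unit vector in $\ker S^*$. This vector is cyclic for $S+S^*$ and has spectral measure $\mu$. The function $f$ is injective on $(-2,2)$ and carries $\mu$ to Haar measure on the circle, so $(w^k\delta_0)_{k\in\Z}$ is an orthonormal basis. The projections $p_+$ and $p_-$ onto the closed spans of the basis vectors with $k>0$ and with $k<0$ satisfy both equations.

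In general the Wold decomposition gives $L=(S\otimes1)\oplus U$ with $U$ unitary, and we take $q_\pm=(p_\pm\otimes1)\oplus\frac12$. A unitary commuting with $L$ also commutes with $L^*$. It therefore preserves both summands and has the form $1\otimes U'$ on the first, which gives the last assertion.
\end{proof}

We can now glue models of the vertex groups. The use of classification to match approximations on an amenable subgroup is due to Schafhauser \cite{Sc2}. The use of creation operators in an ultrapower to control reduced norms goes back to Shlyakhtenko's appendix to \cite{M} and to Ozawa \cite{O}, and it is the method by which doubles are treated in \cite{GKMP} and \cite{GJKPR}.

\begin{theorem}\label{criterion}
Let $\Gamma$ be the fundamental group of a graph of groups with amenable edge groups. Then $\Gamma$ is MF if and only if the vertex groups have models $\pi_v$ such that, for every edge $e$, the models $\pi_{o(e)}\circ\alpha_e$ and $\pi_{o(\bar e)}\circ\alpha_{\bar e}$ induce the same map on $K_0(C_r^*(H_e))$.
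\end{theorem}

\begin{proof}
The vertex groups can be embedded in $\Gamma$ so that $\alpha_e$ and $\alpha_{\bar e}$ become conjugate in $\Gamma$ for every $e$. Restricting a model of $\Gamma$ therefore shows that the condition is necessary. We prove the converse in four steps.

\emph{Step 1: intertwiners.} By Theorem \ref{unique} there are models $\sigma_e=\sigma_{\bar e}$ of the edge groups and unitaries $u_e\in\cQ_\omega$ with
\begin{equation}\label{intertwine}
\pi_{o(e)}(\alpha_e(h))=u_e\sigma_e(h)u_e^*\qquad(h\in H_e).
\end{equation}
Choose unitaries $z_e\in\cQ$ with $\tr(z_e^*z_f)=0$ whenever $e\ne f$. Replace $\pi_v$, $\sigma_e$ and $u_e$ by $\pi_v\otimes1$, $\sigma_e\otimes1$ and $u_e\otimes z_e$, and identify $\cQ\otimes\cQ$ with $\cQ$. Then \eqref{intertwine} still holds, and in addition
\begin{equation}\label{orthogonal}
\tr(u_e^*\pi_v(g)u_f)=0\qquad(e\ne f,\ g\in G_v).
\end{equation}

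\emph{Step 2: a creation operator.} There are only countably many elements $\pi_v(g)$, $\sigma_e(h)$ and $u_e$. Hence they all lie in $\cM=\prod_\omega M_{k_n}$ for suitable unital matrix subalgebras $M_{k_n}\subseteq\cQ$. Put $d_n=k_n^2$ and consider
\[
\cM\ \subseteq\ \cB=\prod\nolimits_\omega(M_{k_n}\otimes\cS_{d_n})\ \subseteq\ \cC=\prod\nolimits_\omega(M_{k_n}\otimes B(\cF_{d_n})).
\]
The products of the normalized traces with the vacuum states define a state $\phi$ on $\cC$, and in turn on $\cC_\omega$. Its restriction to $\cB_\omega$ is the limit trace.

Let $b_1,\dots,b_{d_n}$ be a self-adjoint orthonormal basis of $M_{k_n}$ for the unnormalized trace $\operatorname{Tr}$. Then $\sum_jb_jab_j=\operatorname{Tr}(a)1$ for all $a\in M_{k_n}$. The elements $k_n^{-1/2}\sum_jb_j\otimes l_j$ therefore define an isometry $l\in\cC$ with
\begin{equation}\label{creation}
l^*al=\tr(a)1,\qquad l+l^*\in\cB,\qquad\phi(alc)=0\qquad(a\in\cM,\ c\in\cC).
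\end{equation}

\emph{Step 3: averaging over the edge groups.} Let $F_{e,m}=F_{\bar e,m}$, $m\in\N$, be a left F{\o}lner sequence in $H_e$. By \eqref{creation}, the isometries $\sigma_e(h)l\sigma_e(h)^*$, $h\in H_e$, have mutually orthogonal ranges. Hence
\[
L_{e,m}=|F_{e,m}|^{-1/2}\sum_{h\in F_{e,m}}\sigma_e(h)\,l\,\sigma_e(h)^*
\]
is an isometry, and for $h\in H_e$
\[
\|\sigma_e(h)L_{e,m}\sigma_e(h)^*-L_{e,m}\|^2=\frac{|hF_{e,m}\triangle F_{e,m}|}{|F_{e,m}|}\longrightarrow0 .
\]
So $L_e=L_{\bar e}=(L_{e,m})_m$ is an isometry in $\cC_\omega$ which commutes with $\sigma_e(H_e)$. From \eqref{creation} we also get
\begin{equation}\label{vacuum}
L_e+L_e^*\in\cB_\omega,\qquad\phi(aL_ec)=0\qquad(a\in\cM,\ c\in\cC_\omega).
\end{equation}

Let $o(e)=o(f)=v$ and $g\in G_v$. By \eqref{intertwine} and \eqref{creation}, the element $L_{e,m}^*u_e^*\pi_v(g)u_fL_{f,m}$ is a scalar multiple of
\[
\sum_{h\in F_{e,m}}\sum_{k\in F_{f,m}}\tr\big(u_e^*\,\pi_v(\alpha_e(h)^{-1}g\,\alpha_f(k))\,u_f\big)\,\sigma_e(h)\sigma_f(k)^* .
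\]
If $e\ne f$, every term vanishes by \eqref{orthogonal}. If $e=f$ and $g\notin\alpha_e(H_e)$, every term vanishes because $\pi_v$ preserves the trace. Consequently, for fixed $v$, the isometries
\begin{equation}\label{family}
\pi_v(g)u_eL_e
\end{equation}
have mutually orthogonal ranges, where $e$ runs through the edges with origin $v$ and $g$ through a set of representatives of $G_v/\alpha_e(H_e)$.

\emph{Step 4: the representation.} Represent $\cC_\omega$ faithfully and unitally on a Hilbert space in which $\phi$ is the state of a unit vector $\xi$. Choose one edge $e$ from each pair $\{e,\bar e\}$, apply Lemma \ref{wold} to $L_e$, and put $w_e=w$, $w_{\bar e}=w^*$, $q_e=q_+$ and $q_{\bar e}=q_-$. For every edge $e$, of either orientation, $w_e$ and $q_e$ commute with $\sigma_e(H_e)$, and
\begin{equation}\label{halves}
w_e\in\cB_\omega,\qquad0\le q_e\le L_eL_e^*,\qquad q_e+w_eq_{\bar e}w_e^*=1 .
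\end{equation}
By \eqref{intertwine}, the assignments
\[
\rho|_{G_v}=\pi_v,\qquad\rho(t_e)=u_ew_eu_{\bar e}^*
\]
respect the relations \eqref{relations}. They thus define a homomorphism $\rho:\Pi\to U(\cB_\omega)$. For an edge $[\gamma,e]$ of the Bass--Serre tree put
\[
P_{[\gamma,e]}=\rho(\gamma)u_eq_eu_e^*\rho(\gamma)^* .
\]
This is well defined, since $u_eq_eu_e^*$ commutes with $\rho(\alpha_e(H_e))$, and it is equivariant. Moreover
\[
P_{[\gamma,e]}+P_{[\gamma t_e,\bar e]}=\rho(\gamma)u_e(q_e+w_eq_{\bar e}w_e^*)u_e^*\rho(\gamma)^*=1 .
\]
The edges with origin $[\gamma,v]$ are the $[\gamma g,e]$ with $g$ and $e$ as in \eqref{family}. By \eqref{halves}, the operator $P_{[\gamma g,e]}$ is dominated by the range projection of $\rho(\gamma)\pi_v(g)u_eL_e$. These projections are mutually orthogonal, so the sum of the $P_{[\gamma g,e]}$ is at most $1$.

The stabilizer of $[\gamma,v]$ is $\gamma G_v\gamma^{-1}$. On this subgroup $\rho$ is conjugate to $\pi_v$, and hence weakly contained in the regular representation. By Lemma \ref{tree}(i), $\rho|_\Gamma$ extends to a $*$-homomorphism $C_r^*(\Gamma)\to\cB_\omega$.

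By \eqref{vacuum} and \eqref{halves} we have $P_{[g,e]}\xi=0$ for all edges $[g,e]$ with origin $[1,v_0]$. Lemma \ref{tree}(ii) now gives $\phi(\rho(\gamma))=0$ for $\gamma\in\Gamma\setminus G_{v_0}$, while on $G_{v_0}$ we have $\phi\circ\rho=\tr\circ\pi_{v_0}=\tau$. So the $*$-homomorphism preserves the trace, and $\Gamma$ is MF by Lemma \ref{ultra}.
\end{proof}

Models chosen arbitrarily need not satisfy the condition of the theorem.

\begin{example}
The clock and shift matrices in $M_n$, $n\in\N$, define a model of $\Z^2$. Their Bott index is $\pm1$ \cite{EL}, so this model sends the Bott element of $K_0(C_r^*(\Z^2))$ to a class of dimension $\pm(1/n)_n\ne0$. A model given by commuting matrices sends it to $0$.
\end{example}

The rest of the proof consists in removing infinitesimal errors of this kind. Let $N(G)\subseteq K_0(C_r^*(G))$ be the subgroup generated by the images of $K_0(C_r^*(H))$ for all amenable subgroups $H\subseteq G$. It is countable, and $\tau(N(G))\subseteq\Q$ by Theorem \ref{unique}. For any model $\pi$ and any $x\in N(G)$, the difference $\dim\pi_*(x)-\tau(x)$ is infinitesimal.

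\begin{defn}
A model $\pi$ of $G$ is \emph{balanced} if $\dim\pi_*(x)=\tau(x)$ in ${}^*\Q$ for all $x\in N(G)$.
\end{defn}

It is enough to deal with finitely many classes at a time.

\begin{lemma}\label{local}
Suppose that for every finitely generated subgroup $G_0\subseteq G$, and any finitely many projections $p_i\in M_{r_i}(C_r^*(H_i))$ with $H_i\subseteq G_0$ amenable, there is a model $\pi$ of $G_0$ with $\dim\pi(p_i)=\tau(p_i)$ for all $i$. Then $G$ has a balanced model.
\end{lemma}

\begin{proof}
By continuity of $K_0$, the group $N(G)$ is generated by the classes of a sequence of projections $p_i\in M_{r_i}(C_r^*(H_i))$ with $H_i$ amenable and finitely generated. Choose self-adjoint $a_i\in M_{r_i}(\C[H_i])$ with $\|a_i-p_i\|<1/4$. Say that a map $u$ into $U(\cQ)$ passes the $i$th \emph{rank test} if $1/2$ is not in the spectrum of the real part of $u(a_i)$, and the spectral projection of this real part for $(1/2,\infty)$ has trace $\tau(p_i)$. If $(u_n)$ induces a model $\pi$ of a subgroup containing $H_i$, then $\dim\pi(p_i)=\tau(p_i)$ if and only if $\omega$-almost all $u_n$ pass the $i$th rank test.

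Any finite collection of tests and rank tests involves only a finitely generated subgroup $G_0$. By hypothesis it is passed by a map $G_0\to U(\cQ)$, which we extend arbitrarily to $G$. Enumerate all tests and rank tests, and choose $u_n$ passing the first $n$. The induced model is balanced.
\end{proof}

The correction will be made near a projection of infinitesimal dimension, provided by the following elementary analogue of Popa's local quantization principle.

\begin{lemma}\label{projection}
Let $\pi$ be a model of $G$ and let $\epsilon\in{}^*\Q$ be a positive infinitesimal. There is a projection $p\in\cQ_\omega$ such that $\dim p=\epsilon$ and $p\pi(g)p=0$ for all $g\ne1$.
\end{lemma}

\begin{proof}
Put $c_m=\frac14(m+1)^{-3}$. Let $a_1,\dots,a_m$ be self-adjoint contractions of trace zero in one of the matrix algebras $M_k$ of a fixed increasing sequence with dense union in $\cQ$. We claim that for every rational $0<s\le c_m$ there is a projection $q\in\cQ$ with $\tr(q)=s$ and $\|qa_iq\|\le1/m$ for all $i$.

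We may assume that $k\ge4m^3$, and we choose orthonormal vectors in $\C^k$ one at a time. Suppose that $\xi_1,\dots,\xi_j$ have been chosen, where $0\le j<c_mk$. Let $V$ be the orthogonal complement of these vectors and of their images under $a_1,\dots,a_m$. Its codimension is at most $(m+1)c_mk\le k/2$, so the compression of $a_i$ to $V$ has normalized trace of modulus at most $2(m+1)c_m$. For a uniformly distributed unit vector $\xi\in V$, this normalized trace is the mean of $\langle a_i\xi,\xi\rangle$, and the variance is at most $1/\dim V\le2/k$. The expectation of $\sum_i\langle a_i\xi,\xi\rangle^2$ is therefore at most
\[
m\big(4(m+1)^2c_m^2+2/k\big)\le m^{-2}.
\]
Hence there is a unit vector $\xi_{j+1}\in V$ with $|\langle a_i\xi_{j+1},\xi_{j+1}\rangle|\le1/m$ for all $i$. In this way we get at least $c_mk$ vectors. The compression of each $a_i$ to their span is diagonal, and so has norm at most $1/m$. Any projection in $\cQ$ of trace $s$ below the projection onto this span proves the claim.

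Now list the real and imaginary parts of the $\pi(g)$, $g\ne1$, as $a_1,a_2,\dots$, adding zeros if $G$ is finite. Lift each $a_i$ to a sequence $(a_{i,n})_n$ of self-adjoint contractions of trace zero in the union of the matrix algebras. Write $\epsilon=(\epsilon_n)$ with $0<\epsilon_n\le c_1$, and let $m(n)$ be the largest $m$ with $\epsilon_n\le c_m$. Then $\lim_\omega m(n)=\infty$. The claim gives projections $p_n$ of trace $\epsilon_n$ with $\|p_na_{i,n}p_n\|\le1/m(n)$ for $i\le m(n)$, and we take $p=(p_n)$.
\end{proof}

An element $\kappa\in KK(C_r^*(G),\cQ)$ induces a homomorphism $\kappa_*:K_0(C_r^*(G))\to K_0(\cQ)=\Q$. The next lemma adds any infinitesimal multiple of $\kappa_*$ to a model. It adapts the $KK$-existence argument of \cite{Sc1}, which concerns nuclear maps. Here the model need not be nuclear, because the absorption takes place over the nuclear algebra $\K\otimes\cQ$.

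\begin{lemma}\label{shift}
Let $\pi$ be a model of an infinite group $G$, and put $A=C_r^*(G)$. Let $\kappa\in KK(A,\cQ)$ satisfy $\kappa_*([1])=0$, let $\epsilon\in{}^*\Q$ be infinitesimal and let $X\subseteq K_0(A)$ be finite. Then $G$ has a model $\pi'$ with
\[
\dim\pi'_*(x)=\dim\pi_*(x)+\epsilon\,\kappa_*(x)\qquad(x\in X).
\]
\end{lemma}

\begin{proof}
We may assume that $[1]\in X$ and $\epsilon\ne0$. After changing the signs of $\epsilon$ and $\kappa$ if necessary, we have $\epsilon>0$. Take $p=(p_n)$ from Lemma \ref{projection}. Isomorphisms $\cQ\cong p_n\cQ p_n$ give a unital embedding $j:\cQ\to p\cQ_\omega p$ with $\dim j(q)=\epsilon\tr(q)$ for all projections $q\in\cQ$.

Let $\theta_{g,h}$ be the matrix units of $\K(\ell^2(G))$, and put
\[
I=\K(\ell^2(G))\otimes\cQ,\qquad\cE=A\otimes1+I\subseteq M(I).
\]
As $G$ is infinite, $A$ contains no nonzero compact operator, so the sum defining $\cE$ is direct. Since $p\pi(g)p=0$ for $g\ne1$, the formula
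\[
\Theta(\theta_{g,h}\otimes b)=\pi(g)j(b)\pi(h)^*
\]
defines a $*$-homomorphism $I\to\cQ_\omega$. It satisfies $\Theta((a\otimes1)y)=\pi(a)\Theta(y)$ for $a\in A$ and $y\in I$. Hence it extends to a $*$-homomorphism $\Theta:\cE\to\cQ_\omega$ with $\Theta(a\otimes1)=\pi(a)$. Note that $\tr\circ\Theta$ vanishes on $I$, and that $\dim\circ\Theta_*$ is multiplication by $\epsilon$ on $K_0(I)=\Q$.

Put $J=M_2(I)\cong\K\otimes\cQ$ and define $\iota:A\to M_2(\cE)\subseteq M(J)$ by $\iota(a)=(a\otimes1)\oplus0$. The extension of $\iota$ to the algebra obtained by adjoining a new unit to $A$ comes from a faithful unital representation on $\ell^2(G)\oplus\ell^2(G)$ whose range contains no nonzero compact operator. As $\cQ$ is nuclear, Kasparov's absorption theorem (Theorem 6 of \cite{Ka}) applies. It says that for every $*$-homomorphism $\varphi:A\to M(J)$ there are unitary $1\times2$ matrices $U_n$ over $M(J)$ such that, for all $a\in A$, the differences
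\[
U_n(\varphi(a)\oplus\iota(a))U_n^*-\iota(a)
\]
belong to $J$ and tend to $0$ in norm.

Represent $\kappa$ by a Cuntz pair, that is, by $*$-homomorphisms $\varphi_+,\varphi_-:A\to M(J)$ which agree modulo $J$. Choose $U_n$ as above for $\varphi=\varphi_-$, and put $\psi_\pm=U_n(\varphi_\pm\oplus\iota)U_n^*$. The Cuntz pair $(\psi_+,\psi_-)$ also represents $\kappa$. Both maps agree with $\iota$ modulo $J$, so they take values in $M_2(\cE)$. Thus $(\psi_+)_*-(\psi_-)_*$ is the composition of $\kappa_*$ with $K_0(I)\to K_0(\cE)$. For large $n$ the map $\psi_-$ is close to $\iota$ on finitely many projections representing the elements of $X$, and then $(\psi_-)_*=\iota_*$ on $X$. Fix such an $n$.

The $*$-homomorphism $\psi=(\mathrm{id}_{M_2}\otimes\Theta)\circ\psi_+:A\to M_2(\cQ_\omega)$ now satisfies $\tr\circ\psi=\tau$ and $\dim\psi_*(x)=\dim\pi_*(x)+\epsilon\kappa_*(x)$ for $x\in X$. In particular $\dim\psi(1)=1$, so $\psi$ is unitarily equivalent to $\pi'\oplus0$ for a unital $*$-homomorphism $\pi':A\to\cQ_\omega$. This is the required model.
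\end{proof}

To apply the lemma we need enough elements of $KK(A,\cQ)$. For coarsely embeddable groups they come from the proof of the Novikov conjecture. Kubota \cite{Ku} and Dadarlat \cite{D} have used the same source to produce approximate representations with prescribed $K$-theory.

\begin{prop}\label{balanced}
An MF group $G$ has a balanced model in each of the following cases:
\begin{enumerate}[(a)]
\item $G$ embeds coarsely in Hilbert space;
\item $C_r^*(G)$ satisfies the UCT;
\item $G$ is purely MF.
\end{enumerate}
\end{prop}

\begin{proof}
Put $A=C_r^*(G)$. Finite groups are covered by (c), so in (a) and (b) we assume that $G$ is infinite. We claim that in these two cases there is a $*$-homomorphism $\beta$ from $A$ to a separable $C^*$-algebra $D$ satisfying the UCT such that $\beta_*$ is injective on $N(G)$. In case (b) we take $D=A$.

In case (a), Skandalis, Tu and Yu construct an action of $G$ on a compact metrizable space $Y$ such that the groupoid $Y\rtimes G$ is a-T-menable and $Y$ is equivariantly contractible for every finite subgroup, see the proof of Theorem 6.1 of \cite{STY}. Let $\beta$ be the inclusion of $A$ in $D=C(Y)\rtimes_rG$. By Tu's theorems on a-T-menable groupoids (Th\'eor\`eme 9.3 and Proposition 10.7 of \cite{T}), the assembly map $K_0^{\mathrm{top}}(G;C(Y))\to K_0(D)$ is an isomorphism and $D$ satisfies the UCT. By the contractibility, $K_0^{\mathrm{top}}(G)\to K_0^{\mathrm{top}}(G;C(Y))$ is an isomorphism \cite{Hi}. Naturality now shows that $\beta_*$ is injective on the range of the assembly map $K_0^{\mathrm{top}}(G)\to K_0(A)$. This range contains $N(G)$, because assembly is compatible with inclusions of subgroups and is surjective for amenable groups \cite{HK}. The claim follows.

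By the UCT every homomorphism $K_0(D)\to\Q$ is induced by an element of $KK(D,\cQ)$. Since $\Q$ is divisible, the claim implies that every homomorphism from a subgroup of $N(G)$ to $\Q$ is induced by an element of $KK(A,\cQ)$.

Let $N_0\subseteq N(G)$ be a finitely generated subgroup containing $[1]$, and choose $x_0=[1],x_1,\dots,x_r\in N_0$ forming a basis of $N_0\otimes\Q$. For $1\le i\le r$ pick $\kappa_i\in KK(A,\cQ)$ with $(\kappa_i)_*(x_j)=\delta_{ij}$ for $0\le j\le r$. Starting from any model $\pi$, apply Lemma \ref{shift} successively for $i=1,\dots,r$, with the element $\kappa_i$, the infinitesimal $\tau(x_i)-\dim\pi_*(x_i)$ and the set $X=\{x_0,\dots,x_r\}$. The resulting model $\pi'$ satisfies $\dim\pi'_*(x)=\tau(x)$ for $x\in X$. As ${}^*\Q$ is torsion-free, the same holds for all $x\in N_0$. Lemma \ref{local} finishes cases (a) and (b).

In case (c), let the homomorphisms $u_n$ induce a model $\pi$, and let $G_0$, $H_i$ and $p_i$ be as in Lemma \ref{local}. The assembly map of $H_i$ is surjective and factors through $K_0(\ell^1(H_i))$, so $[p_i]$ comes from $K_0(\ell^1(H_i))$. Amenable groups satisfy the $\ell^1$ Bass conjecture \cite{BCM}, by which the Hattori--Stallings trace of such a class is supported on finitely many conjugacy classes. Thus there is a finitely supported function $c_i$ on $H_i$ with
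\begin{equation}\label{bass}
\varphi(p_i)=\sum_hc_i(h)\varphi(h)
\end{equation}
for every tracial state $\varphi$ on $C_r^*(H_i)$. In particular $\tau(p_i)=c_i(1)$.

The $u_n$ separate the points of $G_0$, so $G_0$ is residually finite by Malcev's theorem. Let $\nu$ be the regular representation of a finite quotient of $G_0$ in which all nontrivial elements of the supports of the $c_i$ remain nontrivial. By Fell's absorption principle, $g\mapsto\pi(g)\otimes\nu(g)$ defines a model $\pi'$ of $G_0$, where we identify $\cQ\otimes M_{\dim\nu}$ with $\cQ$. Since $H_i$ is amenable, each $u_n\otimes\nu$ extends to $C_r^*(H_i)$, and the projections $(u_n\otimes\nu)(p_i)$ lift $\pi'(p_i)$. By \eqref{bass} they all have trace $c_i(1)$. So $\dim\pi'(p_i)=\tau(p_i)$, and Lemma \ref{local} applies again.
\end{proof}

For some amenable subgroups, complex conjugation removes the error without any assumption on the ambient MF group.

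\begin{lemma}\label{conjugate}
Every MF group $G$ has a model $\pi'$ with the following property. If $H\subseteq G$ is amenable and torsion-free and $H_{4k}(H;\Q)=0$ for all $k\ge1$, then $\dim\pi'(p)=\tau(p)$ for every projection $p\in M_r(C_r^*(H))$.
\end{lemma}

\begin{proof}
Let a bar denote complex conjugation of the coefficients in $C_r^*(G)$ and of the matrix entries in $\cQ_\omega$. If $\pi$ is a model, then so is $\bar\pi:a\mapsto\overline{\pi(\bar a)}$. Identifying $M_2(\cQ)$ with $\cQ$, we obtain a model $\pi'=\pi\oplus\bar\pi$ with
\[
\dim\pi'(p)=\tfrac12\dim\pi_*([p]+[\bar p]).
\]
Write $p=x+iy$, where $x$ and $y$ are matrices over the real group $C^*$-algebra $C_r^*(H;\R)$. Then $p\oplus\bar p$ is unitarily equivalent to $\left(\begin{smallmatrix}x&-y\\y&x\end{smallmatrix}\right)$, so $[p]+[\bar p]$ comes from $KO_0(C_r^*(H;\R))$. The real assembly map of $H$ is an isomorphism by \cite{HK} and \cite{BaK}. As $H$ is torsion-free, this gives
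\[
KO_0(C_r^*(H;\R))\otimes\Q\cong KO_0(BH)\otimes\Q\cong\bigoplus_{k\ge0}H_{4k}(H;\Q)=\Q .
\]
Rationally, $[p]+[\bar p]$ is therefore a multiple of $[1]$. Applying $\tau$ shows that the factor is $2\tau(p)$, and so $\dim\pi'(p)=\tau(p)$.
\end{proof}

\begin{theorem}\label{main}
Let $\Gamma$ be the fundamental group of a graph of groups with MF vertex groups and amenable edge groups. Suppose that each vertex $v$ satisfies at least one of the following conditions:
\begin{enumerate}[(a)]
\item $G_v$ embeds coarsely in Hilbert space;
\item $C_r^*(G_v)$ satisfies the UCT;
\item $G_v$ is purely MF;
\item for every edge $e$ with origin $v$, the group $H_e$ is torsion-free and $H_{4k}(H_e;\Q)=0$ for all $k\ge1$.
\end{enumerate}
Then $\Gamma$ is MF. In particular, $C_r^*(\Gamma)$ is an MF algebra.
\end{theorem}

\begin{proof}
Choose a model $\pi_v$ of each vertex group by Proposition \ref{balanced} or Lemma \ref{conjugate}. For every edge $e$ we then have $\dim\circ(\pi_{o(e)}\circ\alpha_e)_*=\tau$ on $K_0(C_r^*(H_e))$. Since $\dim$ is injective, the condition of Theorem \ref{criterion} holds.
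\end{proof}

\begin{cor}\label{exact}
The fundamental group of a graph of exact MF groups with amenable edge groups is exact and MF. In particular, $\star_HG_i$ is MF for every finite or countable family of amenable groups $G_i$ with a common subgroup $H$, and every HNN extension of an amenable group is MF.
\end{cor}

\begin{proof}
Exact groups embed coarsely in Hilbert space (see Chapter 5 of \cite{BO}), so condition (a) holds at every vertex. The fundamental group is exact by \cite{Gu}. Amenable groups are exact and MF.
\end{proof}

For amalgamated free products of Abelian groups the next statement is due to Seebach \cite{Se}.

\begin{cor}\label{ext}
Let $\Gamma$ be as in Theorem \ref{main}. Then $\Ext(C_r^*(\Gamma))$ is a group if and only if $\Gamma$ is amenable.
\end{cor}

\begin{proof}
If $\Gamma$ is amenable, then $C_r^*(\Gamma)$ is nuclear and all its extensions are invertible. Otherwise $C_r^*(\Gamma)$ is not quasidiagonal, by Rosenberg's theorem. An MF algebra which is not quasidiagonal has a non-invertible extension by $\K$, see Section 2 of \cite{Se}.
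\end{proof}

\begin{remark}\label{open}
By Theorem \ref{criterion}, Hayes's conjecture is equivalent to the statement that two MF groups with a common amenable subgroup $H$ always have models which agree on $K_0(C_r^*(H))$. It would follow, together with its version for graphs of groups, if every MF group had a balanced model. We do not know whether this is so, nor do we know an MF group which fails all of (a), (b) and (c).
\end{remark}

\section{More examples of MF groups}

The MF property passes to subgroups. It also passes from a subgroup $G_0$ of finite index $n$ to the whole group $G$, since $C_r^*(G)$ embeds in $M_n\otimes C_r^*(G_0)$ preserving the normalized traces. Together with repeated use of Theorem \ref{main}, these facts give many examples.

\begin{example}
The Baumslag--Solitar group $\langle a,t\mid ta^mt^{-1}=a^n\rangle$ is an HNN extension of $\Z$, so it is MF for all nonzero $m$ and $n$. For $(m,n)=(2,3)$ it is not residually finite, and hence not purely MF. Thus the conclusion of Theorem \ref{main} cannot be strengthened to purely MF, even when all vertex and edge groups are infinite cyclic. The Baumslag--Gersten group
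\[
\langle a,b,t\mid bab^{-1}=a^2,\ tat^{-1}=b\rangle
\]
is an HNN extension of a solvable group, and is therefore MF as well.
\end{example}

\begin{example}
Let $k$ be a finite field. By Nagao's theorem \cite{Ser}, $GL_2(k[x])$ is the amalgamated free product of $GL_2(k)$ and the upper triangular subgroup of $GL_2(k[x])$ over their intersection. Both factors are amenable, so $GL_2(k[x])$ is MF. Here the factors are different and the amalgamated subgroup is not normal.
\end{example}

Fundamental groups of non-positively curved compact $3$-manifolds are known to be MF, see Corollary 1.4 of \cite{GKMP}, where a stronger property is obtained. For the MF property we can drop the curvature assumption, and in particular include all closed graph manifolds.

\begin{prop}
The fundamental group of every compact connected $3$-manifold $M$ is MF.
\end{prop}

\begin{proof}
We refer to \cite{AFW} for the topological facts used here. A manifold with boundary is a retract of its double, and we may pass to a finite cover. So we can assume that $M$ is closed and orientable. By the prime decomposition and geometrization, $\pi_1(M)$ is the fundamental group of a graph of groups in which each edge group is trivial or $\Z^2$, and each vertex group is the fundamental group of a hyperbolic manifold of finite volume or of a compact Seifert fibred manifold. Condition (d) holds at every vertex, so it remains to see that the vertex groups are MF.

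In the hyperbolic case they virtually embed in right-angled Artin groups, by the work of Agol and Wise, and so they are MF by \cite{MT}, see also \cite{GKMP}. A Seifert fibred piece is finitely covered by an orientable circle bundle over a compact orientable surface $\Sigma$. If $\Sigma$ is a sphere, the fundamental group of the bundle is cyclic. If $\Sigma$ has boundary, it is $\mathbb{F}_n\times\Z$, the fundamental group of a graph of infinite cyclic groups. In the remaining case, cutting $\Sigma$ along a non-separating curve exhibits it as an HNN extension of some $\mathbb{F}_n\times\Z$ over $\Z^2$. Each of these groups is MF by Corollary \ref{exact}.
\end{proof}

Several families of free-by-cyclic groups are shown to be purely MF in \cite{GKM}, where the general polynomially growing case is left open. Our last example gives the weaker MF property in that case.

\begin{example}
Let $\Phi$ be a polynomially growing automorphism of $\mathbb{F}_n$. By \cite{BFH}, a power $\Phi^k$ is represented, up to an inner automorphism, by a homotopy equivalence $f$ of a finite graph with the following properties. It fixes the vertices, and the edges $E_1,\dots,E_r$ can be ordered so that $f(E_i)=v_iE_iu_i$, where $u_i$ and $v_i$ are possibly trivial loops in the earlier edges.

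The mapping torus of $f$ is built from one circle for each vertex by adding, for $i=1,\dots,r$, the edge $E_i$ and a $2$-cell. If $t$ and $t'$ are the circles at the initial and terminal vertices of $E_i$, this cell imposes the relation $E_i^{-1}(v_i^{-1}t)E_i=u_it'$. The loops $v_i^{-1}t$ and $u_it'$ have infinite order, since each goes once around the mapping torus. Thus $\mathbb{F}_n\rtimes_{\Phi^k}\Z$ is obtained from copies of $\Z$ by successive amalgamated free products and HNN extensions over $\Z$, and it is MF by Corollary \ref{exact}. It has finite index in $\mathbb{F}_n\rtimes_\Phi\Z$, which is therefore MF too.
\end{example}

\end{document}
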